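\documentclass{amsart}

\usepackage{amssymb,amsthm,amsmath,enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{claim}{Claim}[thm]

\newcommand{\id}{\mathrm{id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\interior}{\operatorname{int}}

\begin{document}

\title[The stable homeomorphism group problem]{A stable solution of the\\homeomorphism group problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 57S05; Secondary 54C55, 55R10, 57N20}
\keywords{homeomorphism group, absolute neighborhood retract, engulfing, Euclidean bundle}

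\begin{abstract}
The homeomorphism group problem asks whether the group $\HH(M)$ of homeomorphisms of a compact $n$-manifold is an absolute neighborhood retract. We show that the answer is affirmative, in every dimension, after stabilization by a torus of fixed dimension. For $k \geq 2n-1$, the map $h \mapsto h \times \id$ from $\HH(M)$ to $\HH(M \times \T^k)$ factors through an open subset of a normed linear space.

It follows that the stable group $\mathrm{TOP}$ has the homotopy type of a CW complex, and that every Euclidean bundle over a compact metric space is stably induced from a finite polyhedron. In particular such a bundle has only finitely many non-zero rational Pontryagin classes. We do not settle the problem without the torus factor.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

Given a compact topological manifold $M$, let $\HH(M)$ denote the group of homeomorphisms of $M$ which fix $\partial M$ pointwise, with the topology of uniform convergence. A metrizable space $Y$ is an \emph{absolute neighborhood retract} (ANR) if every continuous map into $Y$ from a closed subset of a metric space extends to a neighborhood of that subset.

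The group $\HH([0,1])$ is a convex set of functions, and is therefore an ANR. Parameterizations of arcs are equally well behaved. Hoehn, Oversteegen and Tymchatyn \cite{HOT} use a length function, similar to one of Morse \cite{Morse}, to give every path in Euclidean space a parameterization which depends continuously on the path. This yields canonical homeomorphisms between the members of two families of arcs. Neither statement places any restriction on the dimension of the family. Our aim is to control families of homeomorphisms, again with no such restriction, for manifolds of every dimension.

\bigskip
The \emph{homeomorphism group problem} asks whether $\HH(M)$ is an ANR for every compact $n$-manifold $M$; see \cite{West}. The main known results are these:
\begin{enumerate}[label=(\textbf{H\arabic{*}})]
\item $\HH(M)$ is locally contractible (\v{C}ernavski\u{\i} \cite{Cernavskii}, Edwards and Kirby \cite{EK});
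\item $\HH(M)$ is an ANR when $n = 2$ (Luke and Mason \cite{LukeMason});
\item \label{enum:Q} the homeomorphism group of a compact Hilbert cube manifold is an ANR (Ferry \cite{Ferry}, Toru\'nczyk \cite{Torunczyk}).
\end{enumerate}
We know of no published solution for any $n \geq 3$. Local contractibility gives the extension property within finite-dimensional spaces. It also suffices for spaces which are countable unions of finite-dimensional compacta \cite{Haver}. It does not suffice for topological groups in general, since Cauty \cite{Cauty} found a metric linear space which is not an ANR. The difficulty thus lies with infinite-dimensional families.

Let $\T^k = \R^k/\mathbb{Z}^k$. Our main result, Theorem \ref{thm:main}, is the following.
\begin{quote}
\emph{Let $M$ be a compact $n$-manifold and let $k \geq 2n-1$. If $A$ is a closed subset of any metric space and $a \mapsto h_a$ is a continuous map $A \to \HH(M)$, then $a \mapsto h_a \times \id$ extends to a continuous map from a neighborhood of $A$ into $\HH(M \times \T^k)$.}
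\end{quote}
The number $k$ depends on neither the family nor the space which indexes it.

Write $\Top(n)$ for the group of homeomorphisms of $\R^n$ fixing the origin. The theorem has the following consequences:
\begin{itemize}
\item the stable group $\mathrm{TOP}$, taken as the mapping telescope of the groups $\Top(n)$, is homotopy equivalent, and not only weakly equivalent, to a CW complex;
\item the stable classification of Euclidean bundles over an arbitrary compact metric space reduces to the classification over finite polyhedra;
\item a Euclidean bundle over a compact metric space has only finitely many non-zero rational Pontryagin classes.
\end{itemize}
For vector bundles the last statement follows from the vanishing of $p_i$ above half the rank. For Euclidean bundles that vanishing fails, by a theorem of Weiss \cite{Weiss}. In fact, in each rank $n \geq 6$ every $p_i$ can be non-zero (Galatius and Randal-Williams \cite{GRW}), even over a sphere (Krannich and Kupers \cite{KK}). Our result shows that the clutching functions of these bundles over spheres cannot stay in a compact subset of $\Top(n)$.

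\bigskip
The closest earlier result is \ref{enum:Q}. It gives the extension property with the Hilbert cube in place of $\T^k$, but it does not appear to give a finite-dimensional factor or the statements about bundles. As in Ferry's proof, we use extra coordinates to turn a map and an approximate inverse into a homeomorphism.

We also borrow four classical devices: the pair of shears of Klee \cite{Klee}, the stretch between dual skeleta of Stallings \cite{Stallings}, approximation by successive radial engulfings as in Connell \cite{Connell}, and the infinite repetition of Anderson \cite{Anderson}. The new ingredient is a form of engulfing given by a formula in a homeomorphism $g$ and its inverse. The formula still defines a homeomorphism when $g$ and $g^{-1}$ are replaced by arbitrary nearby maps. General position, which is unavailable for infinite-dimensional families, is never used.

\bigskip
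After some general lemmas in Section \ref{sec:extendable}, we define the elementary homeomorphisms in Section \ref{sec:definition} and combine them in Section \ref{sec:properties}. The main theorem is proved in Section \ref{sec:stabilization} and applied to bundles in Section \ref{sec:bundles}. The original problem is the case $k = 0$, and we do not solve it. Section \ref{sec:unstable} states exactly what remains.

\section{Extendable maps}
\label{sec:extendable}

Throughout, maps are continuous, and every metric is denoted by $d$. A homeomorphism is \emph{supported in} a set if it is the identity outside that set.

\begin{defn}
A map $\alpha: A \to Y$ of metrizable spaces is \emph{extendable} if, whenever $A$ is embedded as a closed subset of a metric space $Z$, the map $\alpha$ extends to a neighborhood of $A$ in $Z$.
\end{defn}

\begin{lem}
\label{lem:factor}
A map is extendable if and only if it factors through an open subset of a normed linear space. A composition of maps is extendable if one of its terms is. A pointwise product of finitely many extendable maps into a topological group is extendable.
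\end{lem}

\begin{proof}
By the Arens--Eells theorem, $A$ embeds as a closed subset of a normed linear space, so an extendable map has such a factorization. Conversely, open subsets of normed linear spaces are ANRs, by Dugundji's extension theorem. The second statement follows from the first. For the third, multiply the extensions.
\end{proof}

A metrizable space $Y$ is \emph{locally equiconnected} if there are an open neighborhood $\Omega$ of the diagonal in $Y \times Y$ and a map $\lambda: \Omega \times [0,1] \to Y$ with
\[ \lambda(u,v,0) = u, \qquad \lambda(u,v,1) = v, \qquad \lambda(u,u,t) = u . \]
Every ANR, and in particular every manifold, is locally equiconnected.

We need two facts about a compact manifold $X$, from \cite{Cernavskii} and \cite{EK}.
\begin{enumerate}[label=(\textbf{E\arabic{*}})]
\item \label{enum:contract} There are an open neighborhood $V$ of $\id$ in $\HH(X)$ and a map $c: V \times [0,1] \to \HH(X)$ with $c(v,0) = \id$ and $c(v,1) = v$.
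\item \label{enum:fragment} Let a compact set $C$ be covered by open sets $U_1,\ldots,U_l \subset X \smallsetminus \partial X$. Every $h \in \HH(X)$ which is supported in $C$ and close enough to $\id$ is a product $h_1 \cdots h_l$, where $h_i$ is supported in $U_i$ and depends continuously on $h$.
\end{enumerate}
The factorization \ref{enum:fragment} is the one in the proof of \cite[Corollary 1.3]{EK}. It comes from $l$ successive applications of \cite[Theorem 5.1]{EK}, each of which is continuous in $h$.

In \ref{enum:contract}, replace $c(v,t)$ by $c(v,t)c(\id,t)^{-1}$, so that $c(\id,t) = \id$. Then $\lambda(u,v,t) = c(vu^{-1},t)\,u$ shows that $\HH(X)$ is locally equiconnected.

The next two lemmas adapt arguments of Hanner \cite{Hanner} from spaces to maps.

\begin{lem}
\label{lem:glue}
Consider a locally trivial bundle over a metric space $Z$ with locally equiconnected fiber $Y$, and a section $s$ over a closed set $A \subset Z$. Suppose each point of $A$ has an open neighborhood $W$ carrying a section which agrees with $s$ on $A \cap W$. Then $s$ extends to a section over a neighborhood of $A$.

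In particular, a map $\alpha: A \to Y$ is extendable if it is extendable on each member of an open cover of $A$.
\end{lem}

\begin{proof}
Take the sets $W$ small enough to trivialize the bundle, and replace $Z$ by their union. Choose maps $\psi_i: Z \to [0,1]$, indexed by a linearly ordered set, so that their supports form a locally finite family, the support of $\psi_i$ lies in one of the given sets $W_i$, and the interiors of the sets $\psi_i^{-1}(1)$ cover $Z$. Let $s_i$ be the section over $W_i$. Let $\lambda_i$ be $\lambda$, transported to the fibers over $W_i$ by a trivialization.

Given $z \in Z$, let $i_0$ be the last index with $\psi_{i_0}(z) = 1$, and let $i_1 < \cdots < i_l$ be the later indices with $\psi_i(z) > 0$. Put
\[ u_0 = s_{i_0}(z), \qquad u_j = \lambda_{i_j}\big(u_{j-1}, s_{i_j}(z), \psi_{i_j}(z)\big), \qquad \bar{s}(z) = u_l , \]
wherever this recursion is defined.

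Fix $a \in A$ and an index $i_*$ with $\psi_{i_*} = 1$ near $a$. For $z$ near $a$, run the same recursion from $i_*$ through all later indices $i$ for which the support of $\psi_i$ contains $a$. At $z = a$ every term equals $s(a)$. So this recursion is defined and continuous on a neighborhood of $a$, and it gives $s$ at points of $A$. Shrink the neighborhood so that it meets only supports which contain $a$. A step with $\psi_i(z) = 0$ changes nothing, and a step with $\psi_i(z) = 1$ returns $s_i(z)$. Hence the outcome is $\bar{s}(z)$, and $\bar{s}$ is the required extension.

For the last statement use the trivial bundle, noting that $A \cap W$ is closed in $W$ for each open $W \subset Z$.
\end{proof}

\begin{lem}
\label{lem:limit}
Let $Y$ be locally equiconnected, and let $\alpha,\alpha_1,\alpha_2,\ldots$ be maps $A \to Y$. Suppose that each $\alpha_j$ is extendable, and that $\alpha_{j_i}(a_i) \to \alpha(a)$ whenever $a_i \to a$ and $j_i \to \infty$. Then $\alpha$ is extendable.
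\end{lem}

\begin{proof}
Let $A$ be closed in $Z$, and let $\bar\alpha_j$ extend $\alpha_j$ to a neighborhood of $A$. Choose open neighborhoods $W_1 \supset W_2 \supset \cdots$ of $A$ such that $\bar\alpha_j$ and $\bar\alpha_{j+1}$ are defined on $W_j$, and such that for each $z \in W_j$ there is $a \in A$ with
\begin{equation}
\label{eq:near}
d(z,a), \quad d(\bar\alpha_j(z),\alpha_j(a)), \quad d(\bar\alpha_{j+1}(z),\alpha_{j+1}(a)) \quad \text{all less than } \tfrac{1}{j} .
\end{equation}
Let $\psi_j: Z \to [0,1]$ equal $1$ near $A$ and vanish outside $W_j$. The function $\theta = 1 + \sum_{j \geq 2} \psi_j$ is continuous on $W_1 \smallsetminus A$ and tends to $\infty$ at each point of $A$. Also, $\theta(z) \geq j$ implies $z \in W_j$. Put $\bar\alpha = \alpha$ on $A$, and
\[ \bar\alpha(z) = \lambda\big(\bar\alpha_j(z), \bar\alpha_{j+1}(z), \theta(z) - j\big) \quad \text{when } j \leq \theta(z) \leq j+1 . \]
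The formulas agree where $\theta$ is an integer. As $z \in W_1 \smallsetminus A$ tends to a point $a_0 \in A$, the index $j$ tends to $\infty$. By \eqref{eq:near} and the hypothesis, both $\bar\alpha_j(z)$ and $\bar\alpha_{j+1}(z)$ tend to $\alpha(a_0)$. So $\bar\alpha$ is defined and continuous on a neighborhood of $A$.
\end{proof}

\section{Definition of the pushes $P_J$}
\label{sec:definition}

Fix $n \geq 1$ and put $k = 2n-1$. Let $B_s \subset \R^n$ be the closed ball of radius $s$ about the origin, and give $\T^k$ its flat metric. Put
\[ G = \HH(B_2), \qquad \GG = \HH(B_4 \times \T^k) . \]
We extend the elements of these groups by the identity to $\R^n$ and to $\R^n \times \T^k$.

Fix an integer $q \geq 1$, and the flow $\varphi_t$ of a smooth vector field on $\R^n$ which vanishes outside $B_3$. For $g \in G$ we wish to imitate the flow $g\varphi_t g^{-1} \times \id$, using formulas which do not require $g$ to be invertible.

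\bigskip
Let $\CC$ be the set of all maps $\R^n \to \R^n$ which are the identity outside $B_2$, with the supremum metric. It is a translate of a Banach space. Given any $f,f' \in \CC$, define $\Psi: \R^n \times \R^n \to \R^n \times \R^n$ by
\begin{equation}
\label{eq:Psi}
\Psi(\xi,w) = (x,\eta), \qquad x = f(\xi) + w, \qquad \eta = \xi - f'(x) .
\end{equation}
This is always a homeomorphism, with inverse given by $\xi = \eta + f'(x)$ and $w = x - f(\xi)$. Both $\Psi$ and $\Psi^{-1}$ depend continuously on $(f,f')$.

Fix a map $\beta: [0,\infty) \to [0,1]$ which equals $1$ on $[0,\frac{1}{2}]$ and $0$ on $[1,\infty)$. For $r > 0$ put
\[ \Pi(\xi,w) = \big(\varphi_{\beta(|w|/r)}(\xi), w\big), \qquad P = \Psi \circ \Pi \circ \Psi^{-1} . \]
Then $P$ is a homeomorphism supported in the compact set $\Psi(B_3 \times B_r)$. Call the triple $(f,f',r)$ \emph{admissible} if
\[ \Psi(B_3 \times B_r) \subset \interior B_4 \times \interior B_{1/(2q)} . \]
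The admissible triples form an open subset of $\CC \times \CC \times (0,\infty)$.

\bigskip
Let $\Lambda \subset \T^1$ be the subgroup of order $q$. For an $n$-element set $J \subset \{1,\ldots,k\}$ and $y \in \T^k$, let $y_J \in \T^n$ consist of the coordinates of $y$ indexed by $J$. Let $d_J(y)$ be the distance from $y_J$ to $\Lambda^n$. If $d_J(y) < \frac{1}{2q}$, then $y_J = v + \eta$ for a unique $v \in \Lambda^n$ and a unique $\eta \in \R^n$ with $|\eta| < \frac{1}{2q}$, and $|\eta| = d_J(y)$.

\begin{defn}
For an admissible triple, the \emph{push} $P_J = P_J(f,f',r) \in \GG$ is defined as follows. If $d_J(y) \geq \frac{1}{2q}$, it fixes $(x,y)$. Otherwise it applies $P$ to $(x,\eta)$, leaving unchanged both $v$ and the coordinates of $y$ outside $J$.
\end{defn}

By admissibility $P_J$ is indeed an element of $\GG$, and it depends continuously on $(f,f',r)$.

\section{Properties of the pushes $P_J$}
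\label{sec:properties}

We now take $f = g$ and $f' = g^{-1}$, where $g \in G$. Put
\[ \omega_g(s) = s + \sup\big\{ |u(x_1) - u(x_2)| : u \in \{g,g^{-1}\},\ |x_1 - x_2| \leq s \big\} . \]
Then $\omega_g$ is a homeomorphism of $[0,\infty)$ with $\omega_g(s) \geq s$, and its inverse is $1$-Lipschitz. It depends continuously on $g$, uniformly in $s$. Hence $\omega_g^{-1}(s)$ is jointly continuous in $g$ and $s$.

Let $L \geq 1$ be a Lipschitz constant for all the maps $\varphi_t$, $0 \leq t \leq 1$.

\begin{lem}
\label{lem:push}
Let $g \in G$ and $0 < \rho < \frac{1}{2q}$. Put
\[ r = \omega_g^{-1}(\rho), \qquad \rho^- = \omega_g^{-1}(r/2), \]
so that $0 < \rho^- \leq \rho/2$. Then $(g,g^{-1},r)$ is admissible. If $P_J(g,g^{-1},r)$ takes $(x,y)$ to $(x',y')$, then there is $t \in [0,1]$ such that:
\begin{enumerate}[label=(\roman{*})]
\item \label{enum:y} $d(y,y') \leq 2\rho$;
\item \label{enum:x} $|g^{-1}(x') - \varphi_t(g^{-1}(x))| \leq 2L\rho$;
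\item \label{enum:full} $t = 1$ if $d_J(y) \leq \rho^-$ or $d_J(y') \leq \rho^-$.
\end{enumerate}
\end{lem}

We call $t$ the \emph{time} of the push at $(x,y)$.

\begin{proof}
If $(x,\eta) = \Psi(\xi,w)$, then \eqref{eq:Psi} reads $w = x - g(\xi)$ and $\eta = \xi - g^{-1}(x)$. Therefore
\begin{equation}
\label{eq:moduli}
|\eta| \leq \omega_g(|w|) \qquad \text{and} \qquad |w| \leq \omega_g(|\eta|) .
\end{equation}
For $|\xi| \leq 3$ and $|w| \leq r$ we get $|x| \leq 3 + r < 4$ and $|\eta| \leq \rho$. So the triple is admissible.

If $d_J(y) \geq \frac{1}{2q}$, the point is fixed and $t = 0$ works. Otherwise write $y_J = v + \eta$ and $(x,\eta) = \Psi(\xi,w)$, and put $t = \beta(|w|/r)$. Then $y'_J = v + \eta'$, where $(x',\eta') = \Psi(\varphi_t(\xi),w)$. If $|\eta|$ or $|\eta'|$ is at most $\rho^-$, then $|w| \leq r/2$ by \eqref{eq:moduli}, so $t = 1$. This proves \ref{enum:full}.

If $|w| \geq r$, then $t = 0$ and the point is fixed. If $|w| < r$, then $|\eta|,|\eta'| \leq \rho$ by \eqref{eq:moduli}, which gives \ref{enum:y}. Moreover
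\[ |g^{-1}(x') - \varphi_t(g^{-1}(x))| = |\varphi_t(\xi) - \eta' - \varphi_t(\xi - \eta)| \leq |\eta'| + L|\eta| \leq 2L\rho , \]
which is \ref{enum:x}.
\end{proof}

A single push is guaranteed to have time $1$ only in a thin tube. We next combine pushes so that every point receives total time at least $1$. Let $J_1,\ldots,J_m$ list all the $n$-element subsets of $\{1,\ldots,k\}$.

\begin{prop}
\label{prop:engulf}
Let $\varphi_t$ be the flow of a smooth vector field on $\R^n$ which vanishes outside $B_3$, and let $\delta > 0$. There is an extendable map $g \mapsto E_g$ from $G$ to $\GG$ with the following property. Whenever $E_g(x,y) = (x',y')$, we have $d(y,y') < \delta$, and
\[ |g^{-1}(x') - \varphi_t(g^{-1}(x))| < \delta \quad \text{for some } t \in [1,2m] . \]
\end{prop}

\begin{proof}
The integer $q$ will be chosen at the end, independently of $g$. In the notation of Lemma \ref{lem:push}, define
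\[ \rho_1 = \tfrac{1}{3q}, \qquad r_j = \omega_g^{-1}(\rho_j), \qquad \rho_{j+1} = \tfrac{1}{4}\rho_j^- \quad (1 \leq j \leq m), \qquad \mu = \rho_{m+1} . \]
These are positive continuous functions of $g$. Since $\rho_{j+1} \leq \rho_j/2$, we have
\begin{equation}
\label{eq:scales}
\mu + \sum_{l=j+1}^m 2\rho_l \leq 4\rho_{j+1} = \rho_j^- \qquad (1 \leq j \leq m).
\end{equation}
Write $P_j = P_{J_j}(g,g^{-1},r_j)$, and compose these pushes in the two opposite orders:
\[ U = P_m \circ \cdots \circ P_1, \qquad V = P_1 \circ \cdots \circ P_m . \]

\begin{claim}
\label{claim:full}
Suppose $d_{J_j}(y) \leq \mu$. Along the passage of a point through the factors of $U$ which \emph{ends} at $(x,y)$, the push $P_j$ has time $1$. The same holds along the passage through the factors of $V$ which \emph{begins} at $(x,y)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:full}]
In the first case, the output of $P_j$ is carried to $(x,y)$ by the pushes $P_l$ with $l > j$. In the second, these same pushes carry $(x,y)$ to the input of $P_j$. The function $d_{J_j}$ is $1$-Lipschitz. So by Lemma \ref{lem:push}\ref{enum:y} and \eqref{eq:scales}, its value at that output or input is at most $\rho_j^-$. Now apply Lemma \ref{lem:push}\ref{enum:full}.
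\end{proof}

For $0 < \nu < \frac{1}{2q}$, let $\chi_\nu$ be the homeomorphism of $\T^1$ which commutes with translation by $\frac{1}{q}$ and restricts to the increasing affine bijections
\[ [-\nu,\nu] \to [\nu,\tfrac{1}{q} - \nu] \qquad \text{and} \qquad [\nu,\tfrac{1}{q} - \nu] \to [\tfrac{1}{q} - \nu,\tfrac{1}{q} + \nu] . \]
It moves points by less than $\frac{1}{q}$. For every $s \in \T^1$, at least one of $s$ and $\chi_\nu(s)$ is within $\nu$ of $\Lambda$. Take $\nu = \mu/\sqrt{n}$, let $\chi: \T^k \to \T^k$ apply $\chi_\nu$ to each coordinate, and put $S = \id \times \chi$.

\begin{claim}
\label{claim:dual}
For each $y \in \T^k$ there is $j$ with $d_{J_j}(y) \leq \mu$ or $d_{J_j}(\chi(y)) \leq \mu$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:dual}]
There are $2n-1$ coordinates. So either $y$ or $\chi(y)$ has at least $n$ coordinates within $\nu$ of $\Lambda$.
\end{proof}

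Now define
\[ E_g = S^{-1} \circ V \circ S \circ U . \]
Since $S$ does not change $x$, this is an element of $\GG$.

Follow a point $(x,y)$ through these factors, and let $t_1,\ldots,t_{2m} \in [0,1]$ be the times of the successive pushes. Apply Claim \ref{claim:dual} to the $\T^k$-coordinate of $U(x,y)$. By Claim \ref{claim:full}, some push in $U$ or some push in $V$ has time $1$. Hence $t = t_1 + \cdots + t_{2m}$ lies in $[1,2m]$. Accumulating the errors in Lemma \ref{lem:push} gives
\begin{align*}
|g^{-1}(x') - \varphi_t(g^{-1}(x))| &\leq 2L\rho_1(1 + L + \cdots + L^{2m-1}), \\
d(y,y') &\leq 4m\rho_1 + 2\sqrt{k}/q .
\end{align*}
Both bounds are independent of $g$, and are less than $\delta$ once $q$ is large.

Finally, the formula for $E_g$ makes sense for any $(f,f',r_1,\ldots,r_m,\nu)$ such that all the triples $(f,f',r_j)$ are admissible and $0 < \nu < \frac{1}{2q}$. It defines a map into $\GG$ from an open subset of $\CC^2 \times \R^{m+1}$. The map $g \mapsto E_g$ is its composition with
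\[ g \mapsto \big(g,g^{-1},r_1(g),\ldots,r_m(g),\nu(g)\big) . \]
So it is extendable, by Lemma \ref{lem:factor}.
\end{proof}

\section{Stabilization by a torus}
\label{sec:stabilization}

The time $t$ in Proposition \ref{prop:engulf} varies from point to point. We now choose flows for which this variation does not matter.

Define the $2$-Lipschitz homeomorphism $b$ of $[0,\infty)$ by $b(s) = s/2$ on $[0,2]$, $b(s) = 2s-3$ on $[2,3]$, and $b(s) = s$ on $[3,\infty)$. Let $\tau$ be the homeomorphism of $\R^n$ which preserves each ray from the origin and satisfies $|\tau(\xi)| = b(|\xi|)$.

\begin{lem}
\label{lem:staircase}
For each $N \geq 2$ there are flows $\varphi^1,\ldots,\varphi^{N-1}$ of smooth vector fields vanishing outside $B_3$ such that, for all $\xi \in \R^n$ and all $t_1,\ldots,t_{N-1} \geq 1$,
\[ \big| \varphi^{N-1}_{t_{N-1}} \circ \cdots \circ \varphi^1_{t_1}(\xi) - \tau(\xi) \big| \leq 12/N . \]
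\end{lem}

\begin{proof}
Put $s_j = 3j/N$ for $0 \leq j \leq N$, and $s_{-1} = 0$. For $1 \leq j \leq N-1$, let $\varphi^j$ be the flow of the field $-a_j(|\xi|)\,\xi$, where $a_j: \R \to [0,\infty)$ is smooth and is positive exactly on $(b(s_{j-1}),s_{j+1})$. This interval contains $[b(s_j),s_j]$. So after multiplying $a_j$ by a large constant, we have
\[ \varphi^j_t(B_{s_j}) \subset B_{b(s_j)} \quad \text{for all } t \geq 1 . \]

Let $\xi'$ be the image of $\xi$ under the composition. If $\xi = 0$ or $|\xi| > 3$, then $\xi' = \xi = \tau(\xi)$. Otherwise $s_{j-1} < |\xi| \leq s_j$ for some $1 \leq j \leq N$. No factor increases the norm, so the displayed inclusion gives $|\xi'| \leq b(s_j)$. For $j = N$ this bound holds simply because $b(s_N) = 3$.

The flows $\varphi^l$ with $l \leq j-2$ fix $\xi$. Those with $l \geq j-1$ fix $B_{b(s_{j-2})}$ pointwise, and so preserve its complement. Hence $|\xi'| \geq b(s_{j-2})$.

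Thus $\xi'$ and $\tau(\xi)$ lie on one ray, with norms in $[b(s_{j-2}),b(s_j)]$. This interval has length at most $12/N$.
\end{proof}

\begin{prop}
\label{prop:conjugate}
The map $g \mapsto (g\tau g^{-1}) \times \id$ from $G$ to $\GG$ is extendable.
\end{prop}

\begin{proof}
Fix $N \geq 2$. Apply Proposition \ref{prop:engulf} to each flow $\varphi^j$ of Lemma \ref{lem:staircase}, with a common $\delta$, to obtain maps $g \mapsto E^j_g$. By Lemma \ref{lem:factor}, the product
\[ F^N_g = E^{N-1}_g \circ \cdots \circ E^1_g \]
is an extendable function of $g$. The maps $\varphi^j_t$ with $1 \leq t \leq 2m$ have a common Lipschitz constant. So we can choose $\delta$, depending on $N$ but not on $g$, so that the errors of Proposition \ref{prop:engulf} accumulate to at most $1/N$. By Lemma \ref{lem:staircase}, if $F^N_g(x,y) = (x',y')$ then
\[ |g^{-1}(x') - \tau(g^{-1}(x))| \leq 13/N \qquad \text{and} \qquad d(y,y') \leq 1/N . \]
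Hence $F^N_g$ is uniformly within $\omega_g(13/N) + 1/N$ of $(g\tau g^{-1}) \times \id$.

If $g_i \to g$ and $N_i \to \infty$, then $\omega_{g_i}(13/N_i) \to 0$, and therefore $F^{N_i}_{g_i} \to (g\tau g^{-1}) \times \id$. The result follows from Lemma \ref{lem:limit}.
\end{proof}

Fix a closed round ball $D$ contained in $\{1 < |\xi| < 2\}$, and regard $\HH(D)$ as a subgroup of $G$.

\begin{prop}
\label{prop:ball}
The map $h \mapsto h \times \id$ from $\HH(D)$ to $\GG$ is extendable.
\end{prop}

\begin{proof}
The balls $\tau^j(D) = 2^{-j}D$, $j \geq 0$, are disjoint and shrink to the origin. Given $h \in \HH(D)$, let $\hat{h} \in G$ equal $\tau^j h \tau^{-j}$ on $\tau^j(D)$ for each $j \geq 0$, and the identity elsewhere. The map $h \mapsto \hat{h}$ is an isometric embedding. The homeomorphism $\tau\hat{h}\tau^{-1}$ is the identity on $D$ and agrees with $\hat{h}$ off $D$. Hence
\[ h = \hat{h} \, (\tau\hat{h}\tau^{-1})^{-1} = (\hat{h}\tau\hat{h}^{-1}) \, \tau^{-1} . \]
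Apply Proposition \ref{prop:conjugate} and Lemma \ref{lem:factor}.
\end{proof}

\begin{thm}
\label{thm:main}
Let $M$ be a compact topological manifold of dimension $n \geq 1$, and let $k \geq 2n-1$. Then the map
\[ \sigma: \HH(M) \to \HH(M \times \T^k), \qquad \sigma(h) = h \times \id , \]
is extendable. Equivalently, it factors through an open subset of a normed linear space.
\end{thm}

\begin{proof}
By Lemma \ref{lem:factor} it suffices to treat $k = 2n-1$. Let $M^+$ be $M$ with an external collar attached along $\partial M$, so that $M^+ = M$ if $M$ is closed. Let $h^+$ denote the extension of $h \in \HH(M)$ by the identity. Choose embeddings $e_1,\ldots,e_l: B_4 \to M^+ \smallsetminus \partial M^+$ such that the sets $e_i(\interior D)$ cover $M$.

Fix $h_0 \in \HH(M)$. For $h$ near $h_0$, fact \ref{enum:fragment} applied to $h^+(h_0^+)^{-1}$ gives
\[ h^+ = h_1 \cdots h_l \, h_0^+ , \]
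where $h_i$ is supported in $e_i(D)$ and depends continuously on $h$. Conjugation by $e_i \times \id$, followed by extension by the identity, is a map $\GG \to \HH(M^+ \times \T^k)$. It takes $(e_i^{-1} h_i e_i) \times \id$ to $h_i \times \id$. By Proposition \ref{prop:ball} and Lemma \ref{lem:factor}, the map $h \mapsto h^+ \times \id$ is extendable on a neighborhood of $h_0$. By Lemma \ref{lem:glue} it is extendable on $\HH(M)$. This proves the theorem when $M$ is closed.

In general, let $\pi: M^+ \to M$ collapse the external collar onto $\partial M$, so that $\pi h^+ = h\pi$. Using a collar of $\partial M$ in $M$, choose homeomorphisms $\kappa_j: M^+ \to M$ which converge uniformly to $\pi$. Each map
\[ \sigma_j(h) = (\kappa_j h^+ \kappa_j^{-1}) \times \id \]
is extendable. If $g_i \to h$ in $\HH(M)$ and $j_i \to \infty$, then $\kappa_{j_i} g_i^+$ and $h\kappa_{j_i}$ both converge uniformly to $h\pi$. So $\sigma_{j_i}(g_i) \to \sigma(h)$, and Lemma \ref{lem:limit} completes the proof.
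\end{proof}

The map $h \mapsto (h,h^{-1})$ embeds $\HH(M)$ as a closed subset of the space of pairs of maps $M \to M$. Theorem \ref{thm:main} therefore gives a continuous way to turn approximate homeomorphisms into actual ones.

\begin{cor}
For $M$ and $k$ as above, there is a neighborhood of $\{(h,h^{-1}) : h \in \HH(M)\}$ in the space of pairs of maps $M \to M$, and a map $R$ from this neighborhood to $\HH(M \times \T^k)$, such that $R(h,h^{-1}) = h \times \id$ for all $h$.
\end{cor}

\section{Bundles over compacta}
\label{sec:bundles}

Give $\Top(n)$ the compact-open topology. One-point compactification makes it a subgroup of $\HH(\mathbb{S}^n)$. Let $\Emb(n)$ be the space of embeddings $\R^n \to \R^n$ fixing the origin. Kister \cite{Kister} proved that the inclusion $\Top(n) \subset \Emb(n)$ is a homotopy equivalence.

\begin{thm}
\label{thm:CW}
The stabilization map $\Top(n) \to \Top(3n-1)$ factors up to homotopy through a CW complex. The mapping telescope $\mathrm{TOP}$ of $\Top(1) \to \Top(2) \to \cdots$ has the homotopy type of a CW complex.
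\end{thm}

\begin{proof}
Let $k = 2n-1$. By Theorem \ref{thm:main}, the map $h \mapsto h \times \id$ factors as
\[ \Top(n) \xrightarrow{\ \alpha\ } W \xrightarrow{\ R\ } \HH(\mathbb{S}^n \times \T^k) , \]
with $W$ open in a normed linear space. Regard $O = \R^n \times (-\frac{1}{2},\frac{1}{2})^k$ as an open subset of both $\mathbb{S}^n \times \T^k$ and $\R^{n+k}$. Shrink $W$ so that $R(u)(0) \in O$ for all $u \in W$. By a partition of unity, choose a map $r: W \to (0,\frac{1}{2})$ such that $R(u)$ takes the closed ball of radius $r(u)$ about $0$ into $O$. Define $R': W \to \Emb(n+k)$ by
\[ R'(u)(v) = R(u)\Big( \frac{r(u)\,v}{1 + |v|} \Big) - R(u)(0) . \]
The radial embeddings $v \mapsto ((1-t)r + t)\,v/(1 + (1-t)|v|)$, $0 \leq t \leq 1$, give a homotopy in $\Emb(n+k)$ from $R' \circ \alpha$ to $h \mapsto h \times \id$. By Kister's theorem, $\Top(n) \to \Top(n+k)$ factors up to homotopy through $W$. Being an ANR, $W$ has the homotopy type of a CW complex.

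The homotopy type of a telescope is unchanged by passing to a subsequence, or by replacing its maps by homotopic ones. Interleaving the groups $\Top(n_i)$, where $n_{i+1} = 3n_i - 1$, with the complexes just obtained shows that $\mathrm{TOP}$ is homotopy equivalent to a telescope of CW complexes.
\end{proof}

All bundles below are locally trivial, and products with a fixed space are taken fiberwise.

\begin{thm}
\label{thm:bundles}
Let $M$ be a closed $n$-manifold, $n \geq 1$, and let $K$ be a compact subset of a metric space $Z$.
\begin{enumerate}[label=(\roman{*})]
\item \label{enum:iso} Let $E$ and $E'$ be bundles over $Z$ with fiber $M$, and let $u$ be an isomorphism between their restrictions to $K$. Then $u \times \id$ extends to an isomorphism $E \times \T^{2n-1} \to E' \times \T^{2n-1}$ over a neighborhood of $K$.
\item \label{enum:ext} If $E$ is a bundle over $K$ with fiber $M$, then for some $j$ the bundle $E \times \T^j$ extends over a neighborhood of $K$.
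\end{enumerate}
\end{thm}

\begin{proof}
Let $k = 2n-1$. The homeomorphisms $E_z \times \T^k \to E'_z \times \T^k$, $z \in Z$, form a bundle with fiber $\HH(M \times \T^k)$, and $u \times \id$ is a section of it over $K$. In local trivializations of $E$ and $E'$, this section is the composition of a map into $\HH(M)$ with $\sigma$. It extends locally by Theorem \ref{thm:main}, and Lemma \ref{lem:glue} gives \ref{enum:iso}.

For \ref{enum:ext}, we use induction on the number of compact sets in a cover of $K$ over which $E$ is trivial. The case of one set is clear. Write $K = K' \cup K''$, where $K''$ is one of these sets and $K'$ is the union of the others. After multiplying by a torus, we may identify $E$ over $K'$ with the restriction of a bundle $E'$ over an open set $W' \supset K'$. Over $K''$ we identify $E$ with the restriction of a trivial bundle $E''$ over $Z$.

These identifications give an isomorphism $E' \to E''$ over $K' \cap K''$. By \ref{enum:iso}, after multiplying by another torus, it extends over an open set $W$ with $K' \cap K'' \subset W \subset W'$. The compact sets $K' \smallsetminus W$ and $K'' \smallsetminus W$ are disjoint. Choose disjoint open neighborhoods $O' \subset W'$ and $O''$ of them. Glue $E'$ over $W \cup O'$ to $E''$ over $W \cup O''$ along $W$. The result is the required extension.
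\end{proof}

A \emph{Euclidean bundle} of rank $n$ is a bundle with fiber $\R^n$ and structure group $\Top(n)$. Over a paracompact base, these correspond bijectively, up to isomorphism, to microbundles of rank $n$ \cite{Kister,Holm}, and homotopic maps induce isomorphic microbundles \cite{Milnor}.

\begin{thm}
\label{thm:euclidean}
Let $K$ be a compact subset of the Hilbert cube.
\begin{enumerate}[label=(\roman{*})]
\item \label{enum:poly} If $\zeta$ is a Euclidean bundle over $K$, then for some $j$ the bundle $\zeta \times \R^j$ extends over a neighborhood of $K$, and is induced from a finite polyhedron.
\item \label{enum:unique} If Euclidean bundles $\zeta,\zeta'$ of rank $n \geq 1$ over a neighborhood of $K$ are isomorphic over $K$, then $\zeta \times \R^{2n-1}$ and $\zeta' \times \R^{2n-1}$ are isomorphic over a smaller neighborhood.
\end{enumerate}
\end{thm}

\begin{proof}
A bundle with closed manifold fibers, together with a section, determines a microbundle, and homotopic sections determine isomorphic ones. By Lemma \ref{lem:glue}, a section of such a bundle over a closed set extends to a neighborhood. Let $E$ be the sphere bundle obtained by compactifying the fibers of $\zeta$, and let $s$ be its zero section. The microbundle determined by $E \times \T^j$ and $(s,0)$ is that of $\zeta \times \R^j$.

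For \ref{enum:poly}, extend $E \times \T^j$ by Theorem \ref{thm:bundles}\ref{enum:ext}, and then extend the section $(s,0)$. This extends $\zeta \times \R^j$ over a neighborhood of $K$. That neighborhood contains a set $Y \times \prod_{i>l}[0,1] \supset K$, where $Y \subset [0,1]^l$ is a finite polyhedron. Since this set deformation retracts to $Y$, the bundle is induced from $Y$.

For \ref{enum:unique}, define $E'$ and $s'$ in the same way from $\zeta'$. Theorem \ref{thm:bundles}\ref{enum:iso} extends the given isomorphism to an isomorphism $\bar{u}: E \times \T^{2n-1} \to E' \times \T^{2n-1}$ over a neighborhood $W$ of $K$. The sections $\bar{u} \circ (s,0)$ and $(s',0)$ agree over $K$. Together with the constant homotopy over $K$, they define a section over the closed subset $(W \times \{0,1\}) \cup (K \times [0,1])$ of $W \times [0,1]$. Extending it to a neighborhood shows that the two sections are homotopic near $K$. So their microbundles are isomorphic there.
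\end{proof}

Thus the set of stable classes of Euclidean bundles over $K$ is the direct limit of the corresponding sets for the neighborhoods $Y \times \prod_{i>l}[0,1]$ of $K$.

\begin{cor}
\label{cor:pontryagin}
If $\zeta$ is a Euclidean bundle over a compact metric space $K$, then the class $p_i(\zeta)$ in the singular cohomology group $H^{4i}(K;\mathbb{Q})$ vanishes for all but finitely many $i$.

In particular, given a compact set $C \subset \Top(n)$, there are only finitely many $i$ for which some Euclidean bundle over $\mathbb{S}^{4i}$, with clutching function taking values in $C$, has $p_i \neq 0$.
\end{cor}

\begin{proof}
The classes $p_i$ are natural and stable, so the first statement follows from Theorem \ref{thm:euclidean}\ref{enum:poly}. For the second, apply the first to the bundle over the suspension of $C$ whose clutching function is the inclusion $C \subset \Top(n)$. Every bundle in question is induced from this one.
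\end{proof}

\section{The unstabilized group}
\label{sec:unstable}

The torus was needed at two points. The homeomorphism $\Psi$ uses $n$ extra coordinates to absorb the failure of $f$ and $f'$ to be mutually inverse. Claim \ref{claim:dual} needs $2n-1$ coordinates in all, so that some $n$ of them are available at every point. We do not know the least value of $k$ for which Theorem \ref{thm:main} holds.

The theorem does reduce the original problem to a question about the position of one homeomorphism group inside another.

\begin{cor}
Let $M$ be a compact $n$-manifold, $n \geq 1$. Then $\HH(M)$ is an ANR if and only if $\{h \times \id : h \in \HH(M)\}$ is a neighborhood retract of $\HH(M \times \T^{2n-1})$.
\end{cor}

\begin{proof}
The map $\sigma$ is a closed embedding, and an ANR is a neighborhood retract of any metric space in which it is closed. Conversely, given a retraction of a neighborhood onto the image of $\sigma$, shrink the domains of the extensions provided by Theorem \ref{thm:main} so that they take values in this neighborhood. Composing with the retraction and with $\sigma^{-1}$ gives extensions with values in $\HH(M)$.
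\end{proof}

We have not been able to construct such a retraction in general.

\end{document}
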